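# Every semidefinite program is a Max-Cut program, and the Burer–Monteiro problem is NP-hard right below the Barvinok–Pataki rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Burer–Monteiro factorization generically has no spurious local optima for smooth semidefinite programs (SDPs) once the rank exceeds the Barvinok–Pataki bound. The standard example is the Max-Cut relaxation. We determine how general this example is and how far the rank can be lowered. First, every SDP with a trace bound reduces, in nearly linear size, to the Max-Cut SDP of an unweighted graph of maximum degree 6. The reduction preserves high accuracy and adds one column to the factorization. In the exact setting, threshold problems for the Goemans–Williamson bound and the Lovász number are complete for semidefinite feasibility, as are positive semidefinite and Euclidean distance matrix completion. Second, the Barvinok–Pataki bound is the exact threshold of tractability. On $N$ vertices, the rank-$p$ problem has the same value as the SDP when $N<(p+1)(p+2)/2$, and it is NP-hard as soon as $N\ge(p+1)(p+2)/2$.

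## 1 Introduction

A semidefinite program in standard form reads

$$f^*=\min_{X\in\mathbb S^{n\times n}}\langle C,X\rangle\quad\text{subject to}\quad \mathcal A(X)=b,\ X\succeq0,\tag{SDP}$$

with $\mathcal A(X)_i=\langle A_i,X\rangle$ for $i=1,\dots,m$. Write $\tau(p)=p(p+1)/2$. If the feasible set is compact and nonempty, some optimal solution has rank $r$ with $\tau(r)\le m$ [Barvinok 1995; Pataki 1998]. Burer and Monteiro [2003] therefore substitute $X=YY^\top$, where $Y$ has few columns, and optimize locally over $Y$.

Boumal, Voroninski and Bandeira [2016] justified this approach for *smooth* SDPs, whose constraints regularly define a compact manifold of matrices $Y$. Their main example is

$$\min_{X\in\mathbb S^{N\times N}}\langle C,X\rangle\quad\text{subject to}\quad \operatorname{diag}(X)=\mathbf 1,\ X\succeq0.\tag{MC-SDP}$$

Its factorization lives on a product of spheres:

$$q^*=\min_{Y\in\mathcal M_p}\langle C,YY^\top\rangle,\qquad \mathcal M_p=\{Y\in\mathbb R^{N\times p}:\text{all rows have norm }1\}.\tag{MC-BM}$$

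They prove that if $\tau(p)>N$, then for almost all $C$, every second-order critical point of (MC-BM) yields an optimal solution of (MC-SDP).

This theorem has two restrictions, and each raises a question.

1. *How special are smooth SDPs?* The Max-Cut constraints only fix a diagonal. General SDPs have inequalities and degenerate constraints, and that paper closes by asking about them.
2. *Is the rank condition a limitation of local methods only?* Spurious critical points appear at slightly smaller ranks [Waldspurger and Waters 2020]. This leaves open whether some other algorithm could solve (MC-BM) there.

We answer both. Max-Cut SDPs of unweighted graphs already encode all of semidefinite programming, together with its low-rank factorizations. And unless P = NP, no polynomial-time algorithm solves (MC-BM) with even one column fewer than the Barvinok–Pataki bound.

### A simple example: graphs made of triangles

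Call a simple graph a *triangle graph* if it comes with a partition of its edge set $E$ into triangles. For $Y\in\mathcal M_p$ with rows $y_a$, define the *defect*

$$\operatorname{def}(Y)=\sum_{\text{triangles }\{a,b,c\}}\|y_a+y_b+y_c\|^2,$$

where the sum runs over the partition. If $C$ is the adjacency matrix, then

$$\langle C,YY^\top\rangle=\operatorname{def}(Y)-|E|.\tag{1}$$

So the Goemans–Williamson upper bound on the maximum cut equals $\frac34|E|-\frac14\min_{Y\in\mathcal M_N}\operatorname{def}(Y)$.

Consider two triangles $\{o,u,v'\}$ and $\{o,u',v\}$ that share the vertex $o$. At zero defect,

$$y_u-y_{u'}=y_v-y_{v'}.\tag{2}$$

The rows of $Y$ have fixed length, but their differences do not, and (2) copies a difference from one pair of vertices to another. Moreover, a parallelogram inscribed in a sphere is a rectangle, so copied differences can be forced to be orthogonal. These two facts suffice to impose arbitrary linear equations on a Gram matrix.

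### Notation

We write $\langle A,B\rangle=\operatorname{Tr}(A^\top B)$, and $\|\cdot\|$ is the Euclidean or Frobenius norm. A *spectrahedron* is the solution set of a linear matrix inequality. The feasible set of (MC-SDP) is the *elliptope*.

Except in Theorem 6, the data of (SDP) are integers. We let $L$ be $n$ plus the number of nonzero entries of $A_1,\dots,A_m,b,C$. A positive integer $R$ serves as a trace bound, and $U\ge2$ bounds $R$ and the absolute values of all entries. An *$\varepsilon$-solution* of (SDP) is a matrix $X\succeq0$ with $\|\mathcal A(X)-b\|\le\varepsilon$ and $\langle C,X\rangle\le f^*+\varepsilon$.

## 2 Main results

The first theorem makes no regularity or genericity assumption.

**Theorem 1 (universality).** *From $\mathcal A$, $b$ and $R$ one can construct, in time $L\operatorname{polylog}(LU)$, a triangle graph of maximum degree at most 6 on $N=O(L\log(LU))$ vertices, with distinguished vertices $j^+,j^-$ for $j=1,\dots,n$. For $Y\in\mathcal M_p$, let $\hat Y\in\mathbb R^{n\times p}$ have rows $2R\,(y_{j^+}-y_{j^-})$. Then:*

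*(a) For every $p$ and every $Y\in\mathcal M_p$,*
$$\|\mathcal A(\hat Y\hat Y^\top)-b\|\le (LU)^{O(1)}\sqrt{\operatorname{def}(Y)}.$$
*If $\operatorname{def}(Y)=0$, then also $\operatorname{rank}\hat Y\le p-1$.*

*(b) If $p\ge4$ and $X$ is feasible for (SDP) with $\operatorname{Tr}X\le R$ and $\operatorname{rank}X\le p-1$, then some $Y\in\mathcal M_p$ satisfies $\operatorname{def}(Y)=0$ and $\hat Y\hat Y^\top=X$.*

Suppose that (SDP) is feasible and that $R$ bounds the trace on its feasible set. Then a linear map sends the optimal set of the graph's Max-Cut SDP onto that feasible set. For $p\ge4$, it sends the solutions of rank at most $p$ onto the feasible matrices of rank at most $p-1$.

All proofs are in Appendix A. That of Theorem 1 has two steps:

1. Rewrite $\mathcal A(X)=b$ with one normalization and relations $a+a'=a''$ and $a\perp a'$ among vectors of norm at most 1.
2. Implement each relation by a bounded number of triangles.

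The guarantee for products of spheres now applies to arbitrary constraints. Inequalities are included by adding slack variables on the diagonal of $X$.

**Corollary 2.** *Suppose (SDP) has an optimal solution of trace at most $R$, and let $0<\varepsilon<1$. One can construct a cost matrix $C'\in\mathbb S^{N\times N}$ with $O(N)$ nonzero entries, and a radius $\rho=(\varepsilon/(LU))^{O(1)}$, with the following property. If $\tau(p)>N$, then for almost every cost matrix within $\rho$ of $C'$ entrywise, every second-order critical point $Y$ of (MC-BM) gives an $\varepsilon$-solution $\hat Y\hat Y^\top$ of (SDP).*

Since the reduction has nearly linear size, it also transfers running times.

**Corollary 3.** *Suppose that, for unweighted graphs of maximum degree at most 6, a feasible point of (MC-SDP) within $\varepsilon$ of optimal can be computed in time $N^c\operatorname{polylog}(N/\varepsilon)$, where $c\ge1$. Then for every (SDP) with an optimal solution of trace at most $R$, an $\varepsilon$-solution can be computed in time $L^c\operatorname{polylog}(LU/\varepsilon)$.*

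Thus Max-Cut on bounded-degree graphs has the same high-accuracy exponent as general sparse SDPs. A nearly linear time solver for it would also solve sparse linear programs and linear systems, given a bound on the solution.

For exact decisions, no trace bound is needed. *Semidefinite feasibility* asks whether some $X\succeq0$ satisfies $\mathcal A(X)=b$.

**Corollary 4.** *Semidefinite feasibility is equivalent, under polynomial-time many-one reductions, to deciding whether the Goemans–Williamson bound of a triangle graph of maximum degree at most 6 equals $\frac34|E|$.*

We turn to the second question.

**Theorem 5 (exact threshold).** *There is a constant $c$ with the following property. Given a 3SAT formula of length $s\ge2$, a rank $p\ge1$ and any $N\ge\max\{\tau(p+1),s^c\}$, one can compute in time $N^{O(1)}$ an integer $\theta$ and a graph on $N$ vertices with nonnegative integer weights at most $N^c$. For its weighted adjacency matrix, (MC-BM) satisfies*

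$$q^*\le\theta\ \text{ if the formula is satisfiable},\qquad q^*\ge\theta+3N^2\ \text{ otherwise}.$$

Let $r_N$ be the largest $r$ with $\tau(r)\le N$. Every rank is now accounted for.

| Rank | Status of (MC-BM) | Source |
|---|---|---|
| $p>r_N$ | $q^*$ is the SDP value; for almost all $C$, second-order critical points are optimal | Boumal et al. [2016] |
| $p=r_N$ | $q^*$ is the SDP value, so it can be approximated in polynomial time | Barvinok [1995], Pataki [1998] |
| $1\le p<r_N$ | NP-hard, even to inverse-polynomial accuracy | Theorem 5 |

The gap in Theorem 5 survives any change of each entry of $C$ by at most 1. Hence small random perturbations of the cost, which remove the exceptional instances above the threshold, do not remove the hardness below it.

Finally, if weights are allowed, the projection in Theorem 1 can be replaced by an isomorphism.

**Theorem 6.** *A nonempty set is affinely isomorphic to a face of an elliptope if and only if it is affinely isomorphic to a compact spectrahedron. In particular, every polytope occurs as the optimal set of an instance of (MC-SDP).*

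### Related work

*Landscapes.* Waldspurger and Waters [2020] showed that the rank condition is essentially sharp for the absence of spurious second-order critical points. O'Carroll, Srinivas and Vijayaraghavan [2022] showed that exceptional costs exist up to $p=N/2$. Neither result bounds what other algorithms can do. Smoothed and polynomial-time guarantees are due to Pumir, Jelassi and Boumal [2018] and Cifuentes and Moitra [2022].

Bhojanapalli et al. [2018] and Cifuentes [2021] treat non-smooth SDPs directly, by penalties or through Lagrange multipliers. Their ranks depend on $m$ and can be much smaller than the rank in Corollary 2. The point of that corollary is that the problem can always be put in Max-Cut form.

*Hardness.* NP-hardness in a fixed dimension is known for graph realization [Saxe 1979], rank-constrained completion [E.-Nagy, Laurent and Varvitsiotis 2013] and Grothendieck problems [Briët, Regev and Saket 2015]. Bhardwaj [2026] studies the complexity of recognizing exactness of the Max-Cut relaxation. We know of no earlier hardness result that reaches the Barvinok–Pataki bound.

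Our proof combines two classical devices. One is the construction of high-rank extreme correlation matrices from vectors and their pairwise sums; see Laurent and Poljak [1996], who also study the faces of elliptopes. The other is the use of the Motzkin–Straus theorem for quartic forms on the sphere [Nesterov 2003].

*Universality.* Several special classes of linear programs are as hard as general ones [De Loera and Onn 2006; Průša and Werner 2019; Ding, Kyng and Zhang 2022]. Corollary 3 is modeled on these results and on Kyng and Zhang [2017]. The gadgets are in the spirit of universality for planar linkages [Kapovich and Millson 2002], but they must remain sound in every dimension. Laurent [2000] discusses the unresolved complexity of positive semidefinite and Euclidean distance matrix completion. To our knowledge, their completeness for semidefinite feasibility is new.

## 3 Discussion of the assumptions

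The trace bound $R$ only sets the scale of the encoding, and it enters the size logarithmically. In Corollary 4, repeated squaring removes it.

Corollaries 2 and 3 return approximately feasible matrices. Without a regularity assumption, such a matrix can be far from the feasible set. Theorem 1 at zero defect, and Corollary 4, are exact.

Theorem 1 represents a spectrahedron through the *optimal* set of a smooth SDP. One might prefer to parameterize it by the whole manifold and keep the original cost. This is impossible in general, whatever the manifold and its dimension.

**Proposition 7.** *There is a compact spectrahedron $K\subset\mathbb R^3$ with the following property. For every smooth manifold $\mathcal M$ without boundary and every $C^2$ map $\varphi:\mathcal M\to K$ whose image has convex hull $K$, there is a nonempty open set of costs $c$ for which $\langle c,\varphi\rangle$ has a second-order critical point that is not a global minimizer.*

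So the theorem of Boumal et al. cannot be extended to all compact SDPs by smoothing the search space. Proposition 7 belongs to the study of smooth parameterizations by Levin, Kileel and Boumal [2025].

Theorem 5 uses polynomially bounded weights. We do not claim the same exact threshold for unweighted graphs.

## 4 Examples of universal SDPs

Each problem below is a special case of semidefinite feasibility. Each also contains the problem of Corollary 4, so each is equivalent to semidefinite feasibility. The first three reductions use the fact that three unit vectors sum to zero exactly when their pairwise inner products are $-\frac12$.

**Positive semidefinite completion.** Prescribe $1$ on the diagonal and $-\frac12$ on the edges. A completion exists exactly when zero defect is attainable.

**Euclidean distance matrix completion.** Add a point at squared distance 1 from all vertices, and prescribe squared distance 3 on the edges. This is graph realization with no restriction on the dimension.

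**The Lovász number.** A graph $H$ has $\vartheta(\bar H)\le3$ exactly when its vertices admit unit vectors with inner product $-\frac12$ on every edge [Karger, Motwani and Sudan 1998]. So deciding $\vartheta\le3$ is complete.

**Phase and orthogonal synchronization.** For real $C$, the complex version of (MC-SDP) has the same value, by taking real parts. The version with diagonal blocks $I_d$ and cost $C\otimes I_d$ has $d$ times that value, by taking blockwise traces. So comparing either value with a rational number is complete.

Semidefinite feasibility is at least as hard as comparing integers given by arithmetic circuits [Tarasov and Vyalyi 2008]. The same now holds for all these problems.

## 5 Conclusions

The Max-Cut SDP encodes every semidefinite program, even on unweighted graphs of bounded degree. Given a trace bound, the encoding has nearly linear size and costs one extra column. Its factorization is tractable exactly when the Barvinok–Pataki bound forces it to agree with the SDP.

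These results do not decide whether semidefinite feasibility is in P. They show that it suffices to settle that question for triangle graphs. It also remains open whether universality holds for planar graphs, where Max-Cut itself is solvable in polynomial time.

## Appendix A. Proofs and additional lemmas

### A.1 Gadgets

We identify a vertex with its unit vector. The *value* of an ordered pair $(u,u')$ of distinct vertices is $u-u'$, so all values have norm at most 2. An assignment is *$\delta$-accurate* if every triangle sum has norm at most $\delta$, and *exact* if $\delta=0$. Every $Y$ is $\sqrt{\operatorname{def}(Y)}$-accurate.

A *link* between pairs $(u_0,u_0')$ and $(u_3,u_3')$ consists of two new pairs $(u_1,u_1')$ and $(u_2,u_2')$, three new vertices $o_1,o_2,o_3$, and the six triangles

$$\{o_i,u_{i-1},u_i'\},\qquad\{o_i,u_{i-1}',u_i\},\qquad i=1,2,3.$$

These triangles are edge-disjoint, and each of their edges has a new endpoint. Adding a link to a triangle graph therefore gives a triangle graph.

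**Lemma 8.** *In a $\delta$-accurate assignment, the values of linked pairs differ by at most $6\delta$. Conversely, let $p\ge4$, and let two pairs of unit vectors in $\mathbb R^p$ have the same value $d$, with $\|d\|\le\sqrt2$. Then they extend to an exact assignment of the link in $\mathbb R^p$.*

*Proof.* For the first claim, subtract the two triangle sums at each $o_i$.

For the converse, pairs of value $d$ have the form $(f+d/2,\ f-d/2)$, where $f\perp d$ and
$$\|f\|^2=\phi^2:=1-\|d\|^2/4\in[\tfrac12,1].$$
Let $f_0,f_3$ be the given midpoints. It suffices to find midpoints $f_1,f_2$ with $\|f_{i-1}+f_i\|=1$ for $i=1,2,3$, because we can then set $o_i=-f_{i-1}-f_i$. This condition says that consecutive midpoints make the angle $\alpha$ given by $\cos\alpha=1/(2\phi^2)-1$. Thus $\alpha\in[90^\circ,120^\circ]$.

Work on the sphere of radius $\phi$ in a three-dimensional subspace of $d^\perp$ containing $f_0$ and $f_3$. Obtain $f_1$ by moving from $f_0$ through the angle $\alpha$ along a great circle toward $f_3$. The angle $\psi$ between $f_1$ and $f_3$ is then at most $120^\circ$. A point at angle $\alpha$ from both exists whenever $|\cos\alpha|\le\cos(\psi/2)$. This holds since $|\cos\alpha|\le\frac12\le\cos(\psi/2)$. ∎

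**Lemma 9.** *For each of the relations $a\perp a'$ and $a+a'=a''$ among values of pairs, there is a gadget made of $O(1)$ new vertices and links with these properties.*

*(i) In a $\delta$-accurate assignment, $|\langle a,a'\rangle|$, respectively $\|a+a'-a''\|$, is $O(\delta)$.*

*(ii) If $p\ge4$, the relation holds, and the values have norm at most 1, then the gadget has an exact assignment in $\mathbb R^p$.*

*Proof.* We use the fact that points on a circle of radius at most 1 in $\mathbb R^p$ can be translated onto the unit sphere.

*Orthogonality.* Take vertices $w_{00},w_{10},w_{01},w_{11}$. Link $(w_{10},w_{00})$ and $(w_{11},w_{01})$ to $a$, and link $(w_{01},w_{00})$ to $a'$. Up to $O(\delta)$, the four vertices are $w_{00}$, $w_{00}+a$, $w_{00}+a'$ and $w_{00}+a+a'$. Hence

$$0=\|w_{11}\|^2-\|w_{10}\|^2-\|w_{01}\|^2+\|w_{00}\|^2=2\langle a,a'\rangle+O(\delta).$$

For (ii), translate the rectangle with sides $a,a'$ onto the sphere and apply Lemma 8.

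*Addition.* The points $0,a,a''$ may be collinear, so we pass through the other three faces of a tetrahedron. Take triples of vertices $(u_0,u_1,u_3)$, $(v_1,v_2,v_3)$ and $(w_0,w_2,w_3)$. Writing $\sim$ for a link, impose

$$(u_1,u_0)\sim a,\qquad (v_2,v_1)\sim a',\qquad (w_2,w_0)\sim a'',$$
$$(u_0,u_3)\sim(w_0,w_3),\qquad (u_1,u_3)\sim(v_1,v_3),\qquad (v_2,v_3)\sim(w_2,w_3).$$

Up to $O(\delta)$,

$$a+a'=(u_1-u_3)-(u_0-u_3)+(v_2-v_3)-(v_1-v_3)=(w_2-w_3)-(w_0-w_3)=a''.$$

For (ii), put $P_0=0$, $P_1=a$ and $P_2=a''$, and let $P_3$ be a unit vector orthogonal to $a$ and $a'$. All distances among these points are at most $\sqrt2$. Let $i<j\le2$. If $P_i\ne P_j$, the triangle $P_iP_jP_3$ has height $h\ge1$ from $P_3$, so its circumradius is

$$\frac{\|P_i-P_3\|\,\|P_j-P_3\|}{2h}\le1.$$

If $P_i=P_j$, the two remaining points also lie on a circle of radius at most 1. Translate the three faces separately onto the sphere to obtain the $u$, $v$ and $w$ triples, and apply Lemma 8. ∎

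**Lemma 10.** *Let $c_1,\dots,c_k$ be integers with $\sum_j|c_j|\le2^\kappa$, where $\kappa\ge1$. There is a system of $O(k\kappa)$ addition relations in $z_1,\dots,z_k$ and auxiliary vectors with these properties.*

*(i) If each relation holds up to $\delta$, then $\|\sum_jc_jz_j\|=O(2^\kappa k\kappa\,\delta)$.*

*(ii) If $\sum_jc_jz_j=0$ and all $\|z_j\|\le1$, the system has a solution with all norms at most 1.*

*Proof.* Put $z_{j,0}=z_j$ and impose $z_{j,i+1}+z_{j,i+1}=z_{j,i}$ for $i<\kappa$. If these hold up to $\delta$, then $\|z_{j,i}-2^{-i}z_j\|\le\delta$.

Binary expansion writes $2^{-\kappa}\sum_jc_jz_j$ as a signed sum of at most $k(\kappa+1)$ vectors $2^{-i}z_j$. Introduce a variable for each partial sum, and relate consecutive partial sums by one addition involving the corresponding $z_{j,i}$. Force the empty sum and the full sum to vanish by relations of the form $s+s=s$.

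The errors add up, which gives (i). In (ii), every partial sum has norm at most $2^{-\kappa}\sum_j|c_j|\le1$. ∎

### A.2 Proof of Theorem 1

*The vector system.* Let $\sigma=2R$. The variables are $d_1,d_2,e$, the vectors $x_1,\dots,x_n$, and a vector $z_{jk}$ for each position $(j,k)$ at which some $A_i$ is nonzero. Impose

$$d_1+d_2-2e=0,\qquad x_j\perp e\quad(j=1,\dots,n),\tag{3}$$

$$x_j\perp z_{jk},\qquad (x_j+e)\perp(x_k-z_{jk}),\tag{4}$$

$$3\sigma^2\sum_{j,k}(A_i)_{jk}\,z_{jk}-4b_i\,e=0\qquad(i=1,\dots,m).\tag{5}$$

The sum and the difference in (4) are new variables, each defined by one addition. The linear equations in (3) and (5) are expanded by Lemma 10 with $\kappa=O(\log(LU))$. This gives $O(L\log(LU))$ additions and orthogonality relations.

*The graph.* Start with a triangle $\{t_0,t_1,t_2\}$ and a vertex $w$. Represent $d_1$ by the pair $(w,t_0)$ and $d_2$ by $(t_1,w)$. Represent every other variable by a new pair, and call the pair of $x_j$ by the name $(j^+,j^-)$.

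Add the gadget of Lemma 9 for each relation. If the gadgets need $k$ links to a variable, attach a chain of $k$ new linked pairs to its representing pair, and use each of them once.

Each vertex lies in at most three triangles of the partition, so the degree is at most 6. The bounds on size and construction time follow.

*Proof of (a).* Let $\delta=\sqrt{\operatorname{def}(Y)}$, and give each variable the value of its representing pair. Write $\approx$ for equality up to $(LU)^{O(1)}\delta$. By Lemmas 8–10, relations (3)–(5) hold up to such an error.

Since $\|t_0+t_1+t_2\|\le\delta$, we have $\|t_1-t_0\|^2=4-\|t_0+t_1\|^2\approx3$. Also $d_1+d_2=t_1-t_0$, so (3) gives $\|e\|^2\approx\frac34$.

Expanding the second relation in (4), and using the other orthogonality relations, gives

$$\langle x_j,x_k\rangle\approx\langle e,z_{jk}\rangle.$$

The inner product of (5) with $e$ now gives

$$3\sigma^2\sum_{j,k}(A_i)_{jk}\langle x_j,x_k\rangle\approx3b_i.$$

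The rows of $\hat Y$ are $\sigma x_j$, so this is the claimed bound. If $\delta=0$, those rows are orthogonal to $e\neq0$, and $\operatorname{rank}\hat Y\le p-1$.

*Proof of (b).* Choose unit vectors $t_0,t_1,t_2\in\mathbb R^p$ with sum zero. Put $w=t_0+t_1$ and $e=(t_1-t_0)/2$. Then $\|w\|=\|d_1\|=\|d_2\|=1$ and $\|e\|^2=\frac34$.

Choose $x_j\in e^\perp$ with $\sigma^2\langle x_j,x_k\rangle=X_{jk}$, which is possible because $\operatorname{rank}X\le p-1$. Put $z_{jk}=\frac43\langle x_j,x_k\rangle\,e$. Then (3)–(5) hold.

We have $\|x_j\|^2\le R/\sigma^2\le\frac14$. Hence $z_{jk}$, $x_j+e$ and $x_k-z_{jk}$ have norm at most 1. By Lemma 10, so do the auxiliary variables.

Realize each remaining pair by any two unit vectors with the required difference. Lemmas 8 and 9 extend this to an exact assignment, and $\hat Y\hat Y^\top=X$. ∎

### A.3 Proofs of the corollaries

*Proof of Corollary 2.* For $\lambda>0$, let $C'$ be the symmetric matrix such that

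$$\langle C',YY^\top\rangle=\operatorname{def}(Y)-|E|+\lambda\langle C,\hat Y\hat Y^\top\rangle,$$

obtained by adding $O(L)$ entries to the adjacency matrix. The rows of $\hat Y$ have norm at most $4R$, so $|\langle C,\hat Y\hat Y^\top\rangle|\le M$ for all $Y$, with $M=(LU)^{O(1)}$.

By Theorem 1(b), $|f^*|\le M$ and the value of (MC-SDP) with cost $C'$ is at most $\lambda f^*-|E|$. Any $Y$ within $\lambda\varepsilon$ of that value therefore satisfies

$$\operatorname{def}(Y)+\lambda\langle C,\hat Y\hat Y^\top\rangle\le\lambda(f^*+\varepsilon).$$

It follows that $\langle C,\hat Y\hat Y^\top\rangle\le f^*+\varepsilon$ and $\operatorname{def}(Y)\le\lambda(2M+1)$. By Theorem 1(a), a choice $\lambda=\varepsilon^2/(LU)^{O(1)}$ makes $\hat Y\hat Y^\top$ an $\varepsilon$-solution.

Take $\rho=\lambda\varepsilon/(2N^2)$. An optimal solution for a cost within $\rho$ of $C'$ is within $\lambda\varepsilon$ of optimal for $C'$. The theorem of Boumal et al. stated in Section 1 completes the proof. ∎

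*Proof of Corollary 3.* We have $|f^*|\le LU^2$. Let $h=1/\lceil2/\varepsilon\rceil$, and consider levels $\ell\in h\mathbb Z$ with $|\ell|\le LU^2$.

For a level $\ell$, append a diagonal slack entry $s$ and the constraint $\langle C,X\rangle+s=\ell$. Clear denominators and apply Theorem 1 with trace bound $R+2LU^2$. Solve the graph's SDP to accuracy $\eta$, and accept $\ell$ if the defect found is at most $\eta$.

Every $\ell\ge f^*$ is accepted, by Theorem 1(b). For a suitable $\eta=(\varepsilon/(LU))^{O(1)}$, Theorem 1(a) shows that an accepted level gives $X\succeq0$ with $\|\mathcal A(X)-b\|\le\varepsilon$ and $\langle C,X\rangle\le\ell+\varepsilon/2$.

Bisection finds an accepted level that is either the lowest level or directly above a rejected one. This level is at most $f^*+h$. The search makes $O(\log(LU/\varepsilon))$ calls, on graphs with $O(L\log(LU/\varepsilon))$ vertices. ∎

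*Proof of Corollary 4.* The graph problem is an instance of semidefinite feasibility.

For the converse, we use the bound of Porkolab and Khachiyan [1997]: a feasible system $\mathcal A(X)=b$, $X\succeq0$ with $B$-bit integer data has a solution with $\log\|X\|\le B\,n^{O(\min\{m,n^2\})}$. Hence it has a solution of trace at most $2^{2^k}$, for a known $k$ polynomial in the input length.

Consider the system

$$\mathcal A(X')=\beta_kb,\qquad X'\succeq0,\qquad 2\beta_0=1,\qquad \begin{pmatrix}1&\beta_j\\ \beta_j&\beta_{j+1}\end{pmatrix}\succeq0\quad(0\le j<k).$$

Placing all blocks on the diagonal of one matrix puts it in standard form.

Any solution has $\beta_k\ge2^{-2^k}>0$, so $X'/\beta_k$ solves the original system. Conversely, if the original system is feasible, then $\beta_j=2^{-2^j}$ gives a solution of total trace at most $2k+1$.

Apply Theorem 1 with $R=2k+1$. Zero defect is attainable exactly when the original system is feasible. By (1), this is the stated condition on the Goemans–Williamson bound. ∎

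### A.4 Proof of Theorem 5

For unit vectors $y,y'$ with inner product $x$, and for $t\in(-1,1]$,

$$\min_{\|z\|=1}\big\|\sqrt{2+2t}\,z+y+y'\big\|^2=\frac{4(x-t)^2}{\big(\sqrt{2+2t}+\sqrt{2+2x}\big)^2}\ \ge\ \frac{(x-t)^2}{4}.\tag{6}$$

We construct a sum of squares $F(Y)$ on at most $N$ rows whose coefficients are nonnegative and at most $N^{O(1)}$. Its minimum will distinguish the two cases with a gap of at least $N^{-O(1)}$.

This suffices. Unused rows become isolated vertices, and diagonal terms are constant on $\mathcal M_p$. We then multiply $F$ by a large enough power of $N$ and round the off-diagonal entries of its matrix. Rounding changes the objective by at most $N^2$.

First reduce the formula to the question of whether a graph $G$ on $\nu=s^{O(1)}$ vertices has a clique of size $k$. By adding universal vertices, we may assume that $k$ is even and $4\le k\le\nu$.

**Case 1: $p+1\ge\nu$.** Add isolated vertices so that $G$ has $r=p+1$ vertices. Use rows $y_1,\dots,y_r$ and a row $z_{jl}$ for each $j<l$. These are exactly $\tau(p+1)$ rows.

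Put $\epsilon=1/(4r^2)$ and $t=1-\epsilon$. Let $w_{jl}=1$ on the edges of $G$, and $w_{jl}=2r^2$ on the other pairs. Define

$$F(Y)=\sum_{j<l}w_{jl}\,\big\|\sqrt{2+2t}\,z_{jl}+y_j+y_l\big\|^2.$$

Let $X$ be the Gram matrix of $y_1,\dots,y_r$, and put $\Delta_{jl}=X_{jl}-t$ for $j\ne l$. Since $p=r-1$, the possible matrices $X$ are exactly the singular $r\times r$ correlation matrices.

*Suppose $G$ has a $k$-clique.* Let $\xi\in\{0,\pm1\}^r$ have the clique as its support, with $\mathbf 1^\top\xi=0$. Let $K$ have unit diagonal and off-diagonal entries $-\xi_j\xi_l/(k-1)$. On the clique, $K=(kI-\xi\xi^\top)/(k-1)$. Hence $K\succeq0$ and $K\xi=0$.

Thus $X=t\,\mathbf 1\mathbf 1^\top+\epsilon K$ is a singular correlation matrix. Its entries are at least $1-2\epsilon$, so the denominator in (6) is at least $16(1-\epsilon)$. Only pairs inside the clique contribute, and

$$\min F\le\binom k2\frac{\epsilon^2}{4(1-\epsilon)(k-1)^2}\le\frac{\epsilon^2}{8\,(1-\frac1k-\epsilon)}.\tag{7}$$

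*Suppose $G$ has no $k$-clique.* The theorem of Motzkin and Straus [1965] states that the maximum of $\sum_{jl\in E(G)}\pi_j\pi_l$ over probability vectors $\pi$ is $\frac12(1-1/\omega)$, where $\omega$ is the clique number.

Take any $Y$, and a unit vector $u$ with $Xu=0$. With $\pi_j=u_j^2$ we obtain

$$\sum_{j<l}\frac{u_j^2u_l^2}{w_{jl}}\le\frac12\Big(1-\frac1{k-1}+\frac1{2r^2}\Big)\le\frac12\Big(1-\frac1k-2\epsilon\Big).$$

On the other hand,

$$0=u^\top Xu=t(\mathbf 1^\top u)^2+\epsilon+2\sum_{j<l}\Delta_{jl}u_ju_l.$$

By Cauchy–Schwarz and (6),

$$\epsilon^2\le4\Big(\sum_{j<l}w_{jl}\Delta_{jl}^2\Big)\Big(\sum_{j<l}\frac{u_j^2u_l^2}{w_{jl}}\Big)\le8F(Y)\Big(1-\frac1k-2\epsilon\Big).\tag{8}$$

The lower bound on $F$ given by (8) exceeds the upper bound (7) by at least $\epsilon^3/8$.

**Case 2: $p+1<\nu$.** Now $p\le s^{O(1)}$. Reduce the formula to positive 1-in-3 SAT [Schaefer 1978], in which each clause consists of three variables, exactly one of which must be true.

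Use rows $g_1,\dots,g_{p-1}$, a row $y_0$, and a row $y_j$ for each variable. Let $F$ be the sum of the following terms:

- For each pair $(a,a')$ of the form $(g_i,g_{i'})$ with $i<i'$, or of the form $(g_i,y_j)$ with $j\ge0$, the term $\|\sqrt2\,z+a+a'\|^2$, where $z$ is a new row.
- For each clause $\{j,j',j''\}$, the term $\|y_0+y_j+y_{j'}+y_{j''}\|^2$.

This uses $s^{O(1)}$ rows, which is at most $N$ for a suitable $c$.

Given a satisfying assignment, take an orthonormal basis $g_1,\dots,g_{p-1},y_0$. Set $y_j=y_0$ for true variables and $y_j=-y_0$ for false ones. By (6), $\min F=0$.

Conversely, suppose $F(Y)\le\delta^2$ with $\delta=1/(100p)$. By (6), each listed pair has inner product at most $2\delta$ in absolute value. The Gram matrix of the $g_i$ is therefore at least $\frac12I$, and the projection of each $y_j$ onto their span has squared norm at most $8p\delta^2$.

Let $g$ be a unit normal to that span in $\mathbb R^p$. Each $y_j$ is within $4\sqrt p\,\delta\le0.04$ of $\xi_jg$ for some sign $\xi_j$. For each clause,

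$$|\xi_0+\xi_j+\xi_{j'}+\xi_{j''}|\le0.16+\delta<1,$$

so this sum is zero. Declaring $j$ true when $\xi_j=\xi_0$ satisfies the instance. An unsatisfiable instance therefore has $\min F>\delta^2$. ∎

### A.5 Proof of Theorem 6

A face of an elliptope is its intersection with an affine subspace, so it is a compact spectrahedron.

Conversely, a nonempty compact spectrahedron is affinely isomorphic to a set $\mathcal C=\{X\succeq0:\mathcal A(X)=b\}$ with real data and $n\ge2$. Choose $R$ larger than every eigenvalue of every matrix in $\mathcal C$. For symmetric $X$, define

$$Z(X)=\begin{pmatrix}RI&X-RI\\X-RI&RI\end{pmatrix}\oplus\bigoplus_{a=2}^{n}\begin{pmatrix}RI&X\\X&RI\end{pmatrix}.$$

The first block is orthogonally similar to $X\oplus(2RI-X)$, and the others to $(RI+X)\oplus(RI-X)$. So if $\mathcal A(X)=b$, then $Z(X)\succeq0$ exactly when $X\in\mathcal C$.

Denote the coordinate vectors of the two halves of block $a$ by $g_{ja}$ and $h_{ja}$, for $j=1,\dots,n$. Let $\mathcal V$ consist of the following vectors:

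1. all coordinate vectors;
2. all sums of two distinct coordinate vectors, except those of the form $g_{ja}+h_{la}$;
3. the vectors $g_{j1}+g_{ja}+h_{l1}-h_{la}$, for all $j,l$ and $a\ge2$;
4. the vectors $\sum_a\big(g_{aa}+\sum_lB_{al}h_{la}\big)$, where $B$ runs through a basis of the orthogonal complement in $\mathbb R^{n\times n}$ of $\ker\mathcal A\subset\mathbb S^{n\times n}$.

Consider the conditions $v^\top\Delta v=0$ for all $v\in\mathcal V$, on a symmetric matrix $\Delta$.

- Types 1 and 2 say that all entries vanish except the entries $D^{(a)}_{jl}=g_{ja}^\top\Delta h_{la}$ and their transposes.
- Type 3 then says that all the matrices $D^{(a)}$ equal one matrix $D$.
- Type 4 then says that $\langle B,D\rangle=0$ for each $B$, that is, $D\in\ker\mathcal A$.

Fix $X_0\in\mathcal C$ and put $\rho_v=(v^\top Z(X_0)v)^{1/2}$. Applying the above to $\Delta=Z-Z(X_0)$ gives

$$\{Z\succeq0:\ v^\top Zv=\rho_v^2\text{ for all }v\in\mathcal V\}=Z(\mathcal C).\tag{9}$$

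A kernel vector of $Z(X_0)$ is supported on the first block and has two equal halves. No $v\in\mathcal V$ has this form, so every $\rho_v$ is positive.

Index the rows of $Y$ by $\mathcal V$, and write $y_\alpha$ for the row of the $\alpha$-th coordinate vector. Consider (MC-SDP) with cost

$$\sum_{v\in\mathcal V}\Big\|\rho_vy_v-\sqrt R\sum_\alpha v_\alpha y_\alpha\Big\|^2.$$

This is a nonnegative linear function of $YY^\top$. It vanishes exactly on the matrices with entries $v^\top Zv'/(\rho_v\rho_{v'})$, where $Z$ belongs to (9). These matrices form a face of the elliptope, and they depend affinely and injectively on $X\in\mathcal C$. ∎

### A.6 Proof of Proposition 7

Let

$$K=\{(x,y,t):\ \|(x-t,y)\|\le2t,\quad \|(x+t,y)\|\le2t,\quad t\le1\}.$$

This truncated cone over a lens is described by two $2\times2$ matrix inequalities and one linear inequality. Let $K^*$ be the cone of costs that are minimized over $K$ at the origin. It is closed and convex, with nonempty interior.

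We first show that $K^*$ is not a spectrahedron. The point $k_0=(0,\sqrt3,1)$ is a corner of the lens. The costs in $K^*$ that vanish at $k_0$ form a face, generated by the two tangent functionals $c_\pm=(\pm1,-\sqrt3,3)$. So the ray of $c_+$ is a face of $K^*$.

A vector exposing this ray would lie in the cone generated by $K$ and be orthogonal to $c_+$. By strict convexity of the disk, it would be a multiple of $k_0$, and hence also orthogonal to $c_-$. So the ray is not exposed. All faces of a spectrahedron are exposed [Ramana and Goldman 1995], which proves the claim.

The origin is an extreme point of $K$, so $\varphi(y_0)=0$ for some $y_0\in\mathcal M$. In a chart at $y_0$, the gradient and Hessian of $\langle c,\varphi\rangle$ depend linearly on $c$. The set $Q$ of costs for which $y_0$ is second-order critical is therefore a spectrahedron.

It contains $K^*$, because minimizers are second-order critical, and the containment must be strict. Since $Q$ is convex with nonempty interior and $K^*$ is closed, $Q\setminus K^*$ has nonempty interior. For every cost in that set, $\langle c,\varphi\rangle$ takes a negative value, so $y_0$ is second-order critical but not a global minimizer. ∎
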